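\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\X{{\mathcal X}}
\def\NN{{\mathcal N}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\TP{{\mathcal P}}
\def\qq{{\mathfrak q}}
\def\la{\langle}
\def\ra{\rangle}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}

\title[Cubic NLS on the line with space-time white noise]
{The cubic nonlinear Schr\"odinger equation on the line with additive
space-time white noise and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cubic nonlinear Schr\"odinger equation, focusing or defocusing, is
considered on the whole line with a complex additive noise which is white in
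time and in space. The noise is neither smoothed nor localized. The solutions
of the Wick ordered equations with a truncated nonlinearity are shown to
converge in law, modulo a phase which is constant in space, when the frequency
cutoff and the spatial cutoff are removed. The limit is a Markov process defined
for all times. It does not depend on the cutoff functions and it differs from
the linear evolution. At each time the convergence holds in total variation at
a polynomial rate. Complete integrability is not used. An application to error
probabilities in optical fibers is given.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A signal in an optical fiber with distributed amplification is usually modeled
by the stochastic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{e1}
i\partial_tu-(\Delta u+\lambda|u|^2u)=\partial_tW,\qquad x\in\R,\quad t\geq0,
\quad\lambda\in\R,
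\end{equation}
see \cite{FKLT}. Here $W$ is a complex cylindrical Wiener process on $L^2(\R)$,
normalized by $\E|\la W(t),\varphi\ra|^2=t\|\varphi\|^2$, so that the right
hand side is a space-time white noise. Any other intensity of the noise reduces
to this one by multiplying $u$ by a constant and changing $\lambda$.
\vspace{0.3cm}

Mathematical work on the line has dealt with modified noises. The Cauchy theory
of \cite{dBD}, the large deviations and support theorems of Gautier \cite{Ga}
and the study of the timing jitter in \cite{DG} replace $W$ by $\Phi W$, with
$\Phi$ Hilbert--Schmidt. Such a noise is colored and decays at infinity. Both
restrictions are pointed out in \cite{Ga}, where the white noise is left aside
because the group has no smoothing effect. Rougher Hilbert--Schmidt noises are
treated in \cite{OPW}.

White noise lies just below the scaling regularity $H^{-1/2}$, and the
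deterministic equation is well posed in $H^s(\R)$ exactly for $s>-1/2$, see
\cite{HKV}. On the circle, Forlano, Oh and Wang \cite{FOW} proved local well
posedness of the renormalized equation when the noise is smoothed by an
arbitrarily small fraction of a derivative. They showed that the white case is
critical and left it open. Deya \cite{De} has recently obtained the flow of the
unforced defocusing equation on the circle for white noise initial data. His
proof rests on complete integrability, as does the construction by Killip,
Murphy and Vi\c{s}an \cite{KMV} of the white noise dynamics of the
Korteweg--de Vries equation on the line. The forcing in (\ref{e1}) destroys the
conserved quantities. The line brings a further difficulty: the speed of
propagation is infinite, and waves of unit size reach a bounded region from
arbitrarily far away.\vspace{0.3cm}

In this article the dynamics of (\ref{e1}) is constructed. Let $\psi$ and
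$\chi$ be real functions of $C_c^\infty(\R)$ equal to one near zero. For
$N\geq3$ set $P=\psi(-i\partial_x/N)$, $\chi_N=\chi(\cdot/N)$ and
$c_N=\frac N{2\pi}\int\psi^2$, and consider
\begin{equation}\label{e2}
i\,du_N-\Big(\Delta u_N+\lambda P\big[\chi_N(|Pu_N|^2-2tc_N)Pu_N\big]\Big)dt=dW,
\qquad u_N(0)=u_0.
\end{equation}
Only the nonlinearity is truncated. Without the cutoffs, the Wick counterterm
would merely multiply the solution by a phase. We identify $u$ with
$e^{i\theta}u$ for every real constant $\theta$; equivalently, we study
$u(t,x)\bar u(t,x')$.

The main result is Theorem \ref{t1}. For every $\lambda$ and every $u_0\in H^1$
with $xu_0\in L^2$, for instance a soliton or zero, the whole family $u_N$
converges in law modulo the phase, globally in time. The limit is a Markov
process which does not depend on $\psi$ and $\chi$, and the laws at time $t$
converge in total variation at a rate $N^{-\gamma}$. Proposition \ref{p7} shows
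that the nonlinearity survives in the limit. The solution is defined by this
limit in law. We do not prove pathwise convergence, or a large deviation
principle for the limit.\vspace{0.3cm}

The proof works with the square roots of the densities of the laws with respect
to white noise. The nonlinearity acts on them by a skew-symmetric operator on
Fock space. The dispersive estimates for this operator lose a power of the order
of the chaos and a power of $\log N$, which rules out a direct use of Gronwall's
lemma. Three arguments replace it. First, a measure preserving map which is
close in probability to a polynomial cannot raise the degree of a function by
much. Together with the dissipation of entropy, this allows us to truncate the
chaos at an order which is a small power of $N$. Second, the critical terms in
the commutator of the nonlinearity at two nearby times cancel, except for a
linear term. The equation can then be replaced by a splitting scheme. Third, the
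nonlinearity almost commutes with changes of phase which vary slowly in position
and frequency. This controls the action of fast and distant waves.

Several ingredients come from elsewhere. The use of white noise of growing
variance in place of an invariant measure is taken from \cite{OQS}, see also
\cite{FOW}. Generators of singular stochastic equations are studied on Fock
space in \cite{GP}, and the Fock representation of the Galerkin NLS flow appears
in \cite{De}. Our trace estimates are of the type introduced in \cite{KM}, and
Young integrals are used for dispersive equations in \cite{CG}. The restriction
of a Gaussian polynomial to a random circle is an idea that Kane \cite{Ka} used
for threshold functions. The expansion around a coherent state goes back to Hepp
\cite{He}.\vspace{0.3cm}

Section \ref{s2} collects notations and estimates on the group and the
nonlinearity. The three arguments above occupy sections \ref{s3}, \ref{s4} and
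\ref{s5}. The main theorem is proved in section \ref{s6}, and section \ref{s7}
contains the applications.

\section{Notations and preliminary results}\label{s2}

We write $H=L^2(\R;\mathbb C)$, $\la f,g\ra=\int f\bar g$, $D=-i\partial_x$ and
$S(t)=e^{-it\Delta}$. Hilbert norms and operator norms are denoted by
$\|\cdot\|$. The space $\Sigma$ has the norm
$\|f\|_\Sigma=\|f\|+\|xf\|+\|Df\|$. The dual of the domain of
$(|x|^2-\Delta)^{r/2}$ in $L^2(\R^d)$ is $\mathcal H^{-r}(\R^d)$, and
$\X=\mathcal H^{-2}(\R)$. The group $S$ acts continuously on $\X$, the paths of
$W$ are continuous in $\X$, and the nonlinearity of (\ref{e2}) is locally
Lipschitz from $\X$ into $H$. Thus (\ref{e2}) has a unique maximal mild solution.

A final time $T$ is fixed and $\Lambda=\log N$. The constants in $\lesssim$ may
depend on $T$, $\psi$, $\chi$, $u_0$, an upper bound for $|\lambda|$, and
exponents or orders of expansion which have been fixed. They do not depend on
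$N$ or on the other parameters.

\subsection{Properties of the group}
For $\zeta=(p,q)\in\R^2$ let
$$w_\zeta=e^{i(px+qD)}=e^{ipq/2}e^{ipx}e^{iqD},\qquad\text{so that}\quad
S(t)w_{(p,q)}S(-t)=w_{(p,q+2tp)}.$$
An operator $B=\int w_\zeta\,\nu(d\zeta)$ is called \emph{slow of size $M$} if
$\int(1+N|\zeta|)|\nu|(d\zeta)\leq M$. Sizes multiply under composition, and
$\|[w_\zeta,B]\|\lesssim M|\zeta|$. By Fourier inversion, $P$ and
$Z_t=S(-t)\chi_NS(t)$, $0\leq t\leq T$, are slow of size $O(1)$, with
$\nu(\R^2)=1$. Also $t\mapsto PZ_t$ is Lipschitz uniformly in $N$, because
$\|P[\Delta,\chi_N]\|\lesssim1$.

Let $C_2F(x)=F(x,x)$ and $C_3F(x)=F(x,x,x)$. We expand functions of two
variables on the waves $e^{i(\xi_1x_1+\xi_2x_2)}$ and set $\eta=\xi_1-\xi_2$. We
expand functions of three variables on $e^{i(\xi_1x_1-\xi_2x_2+\xi_3x_3)}$ and
set $k=\xi_1-\xi_2$, $l=\xi_3-\xi_2$. Functions of $\eta,k,l$ act as Fourier
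multipliers. Define
\begin{align*}
\CC_2(t)&=S(-t/2)\,C_2\,\big(S(t)\otimes S(t)\big)=C_2\,e^{it\eta^2/2},\\
\CC_3(t)&=S(-t)\,C_3\,\big(S(t)\otimes S(-t)\otimes S(t)\big)=C_3\,e^{-2itkl}.
\end{align*}
Finally, let $\DD(t,k)F$ be the Fourier transform at $k$ of
$C_2(S(t)\otimes S(-t))F$.

\begin{lmm}\label{l1}
Let $\|F\|\leq1$ and let the frequencies of $F$ be $O(N)$. Let $I\subset[0,T]$
be an interval and $M\geq1$. Then $\|\CC_2(t)F\|\lesssim N^{1/2}$,
$\|\CC_3(t)F\|\lesssim N$ and

\noindent i/ $\|\CC_2F\|_{L^2(I;H)}\lesssim|I|^{1/4}$; this norm is also
$O(M^{-1/2})$ if $|\eta|\geq M$ on the spectrum of $F$;

\noindent ii/ $\|\CC_3F\|_{L^2(0,T;H)}\lesssim\Lambda$; moreover
$\|\int_I\CC_3(t)F\,dt\|\lesssim\Lambda M^{-1/2}$ if $|kl|\geq M$ on the
spectrum of $F$;

\noindent iii/ $\int\|\DD(\cdot,k)F\|_{L^2(0,T)}\,dk\lesssim\Lambda$.

\noindent The same holds when $F$ takes its values in a Hilbert space.
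\end{lmm}
\begin{proof}
When the frequency of the trace is fixed, each quantity is an integral
$\int e^{it\phi}\hat F$ over the remaining frequencies. On a set of measure $A$,
its square is at most $A\int|\hat F|^2$. This gives the pointwise bounds. On a
set whose Lebesgue measure is sent by $\phi$ to a measure of density at most
$A$, the inequality of Cauchy--Schwarz and Plancherel's identity give
$\int_\R|\int e^{it\phi}\hat F|^2dt\leq2\pi A\int|\hat F|^2$.

For $\phi=\eta^2/2$ the density is $O(1/M)$ on $|\eta|\geq M$, and the rest has
measure $2M$. We obtain i/, splitting at $|\eta|=|I|^{-1/2}$ for the first bound.
For $\phi=-2kl$ and $|k|,|l|\lesssim N$, the set $|kl|\leq1$ has measure
$O(\Lambda)$, and the density is $O(\Lambda)$ elsewhere. This gives the first
part of ii/. The second follows by integrating in $t$, since
$\iint_{|kl|\geq M}(kl)^{-2}\lesssim\Lambda/M$. In iii/ the phase has slope $2k$.
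The square of the norm at $k$ is thus
$O(\min(N,|k|^{-1}))\int|\hat F|^2$, and we apply Cauchy--Schwarz on
$|k|\lesssim N$.
\end{proof}

\subsection{Statistical properties of the noise}
Let $\mu$ be the law of $W(1)$ on $\X$, the white noise measure. Densities are
taken with respect to $\mu$ and compared by the Hellinger distance
$d(\rho,\rho')=\|\sqrt\rho-\sqrt{\rho'}\|$. It dominates the total variation
distance, and Markov operators contract it.

We identify $L^2(\mu)$ with the symmetric Fock space over $H\oplus H$, see
\cite{Ja}. The annihilation operators are $a(x)=\delta/\delta\bar y(x)$ and
$b(x)=\delta/\delta y(x)$, and multiplication by $y(x)$ is $a(x)+b^*(x)$. The
number operator is $\NN$, and $\Pi_n$ is the projection on the chaoses of order
at most $n$. Elements of its range are said to have degree at most $n$. For
$p\geq2$ they satisfy $\|F\|_{L^p}\leq p^{n/2}\|F\|$, also when they are Hilbert
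valued.

A normally ordered monomial with $j$ annihilation and $j'$ creation operators
has a \emph{kernel} $A:H^{\otimes j}\to H^{\otimes j'}$. On a chaos of order at
most $n$ it acts as $A\otimes{\rm Id}$, followed by symmetrization and
multiplication by a number $O(n^{(j+j')/2})$. Estimates on kernels therefore
give estimates on monomials, with this factor. For a bounded operator $w$ on
$H$, with transpose $w^{\rm T}$, we set
$$Q(w)=\iint w(x,x')\big(a^*(x)a(x')-b^*(x')b(x)\big)dx\,dx'.$$
This is the sum of the actions of $w$ on the variables of type $a$ and of
$-w^{\rm T}$ on those of type $b$. We have $Q(w)^*=Q(w^*)$ and
$[Q(w),Q(w')]=Q([w,w'])$. If $\sigma$ is skew-adjoint, $e^{Q(\sigma)}$ is the
composition with $e^{-\sigma}$. In particular $Q(1)$ vanishes on \emph{phase
invariant} functions, those with $F(e^{i\theta}y)=F(y)$.

We also use the path space $\Omega=\{\omega\in C([0,T];\X):\omega(0)=0\}$ with
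the law $\PP$ of $W$. Its Cameron--Martin space is identified, by
differentiation, with $L^2(0,T)\otimes H$. The notations $\NN$ and $\Pi_n$ are
kept on $\Omega$. For $r>0$ let $e_r=r^{-1/2}1_{[0,r]}$ and
$y_r(\omega)=r^{-1/2}\omega(r)$, which has law $\mu$. The \emph{lift at level
$r$} of a vector field $v:\X\to H$ is the field $e_r\otimes v(y_r)$ on $\Omega$.
It moves $y_r$ with velocity $v(y_r)$ and fixes the increments of $\omega$ after
time $r$. In Fock space, lifting amounts to replacing $a(x)$, $b(x)$ by the
annihilation operators of $e_r\otimes\delta_x$.

\subsection{The nonlinearity}
In the variable $y_N(t)=t^{-1/2}S(-t)u_N(t)$, equation (\ref{e2}) reads
\begin{equation}\label{e3}
\begin{gathered}
dy=-\frac y{2t}\,dt+t^{-1/2}d\tilde W+v(t,y)\,dt,\\
v(t,y)=-i\lambda t\,S(-t)P\big[\chi_N(|PS(t)y|^2-2c_N)PS(t)y\big],
\end{gathered}
\end{equation}
where $\tilde W$ has the law of $W$. If $v=0$, densities evolve from time $s$ to
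time $t$ by the Ornstein--Uhlenbeck operator $(s/t)^{\NN/2}$.

To a field $v$ we associate the operator $G=-v\cdot\nabla=-\int(vb+\bar va)dx$.
Put $a(t,x)=(PS(t)a)(x)$ and $b(t,x)=(\overline{PS(t)}\,b)(x)$, where the bar
conjugates the integral kernel, and $\qq=a^*a-b^*b$. Wick products are normally
ordered products. For the field (\ref{e3}), $G(t)$ is therefore the normal
ordering of $-i\lambda t\int\chi_N(a+b^*)(a^*+b)\qq\,dx$, with all operators
taken at $(t,x)$. Hence $G=G_{-1}+G_0+G_1$, where
\begin{equation}\label{e4}
\begin{gathered}
G_{-1}(t)=-i\lambda t\int\chi_N\,(a^*a^2b-b^*ab^2)\,dx,\qquad G_1=-G_{-1}^*,\\
G_0(t)=-i\lambda t\int\chi_N\,(a^{*2}a^2-b^{*2}b^2)\,dx.
\end{gathered}
\end{equation}
In particular $G$ is skew-symmetric. The first monomials of $G_{-1}$ and $G_0$
have the kernels
\begin{equation}\label{e5}
-i\lambda t\,PZ_t\,\CC_3(t)(P\otimes\bar P\otimes P),\qquad
-i\lambda t\,P^{\otimes2}\CC_2(t)^*Z_{t/2}\,\CC_2(t)P^{\otimes2}.
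\end{equation}
Complex conjugation exchanges $a$ and $b$, and exchanges the first and second
monomials. It is thus enough to estimate (\ref{e5}). We write
$G(I)=\int_IG(t)dt$.

\begin{lmm}\label{l2}
For $n\geq1$ and every interval $I\subset[0,T]$,
\begin{equation}\label{e6}
\|v(t)\|_{L^2}\lesssim N^2,\qquad\|G(t)\Pi_n\|\lesssim n^2N,\qquad
\|G(I)\Pi_n\|\lesssim n^2\Lambda|I|^{1/2}.
\end{equation}
For disjoint intervals $I$ of length at most $\ell$ and $j\in\{-1,0,1\}$,
\begin{equation}\label{e7}
\Big(\sum_I\|G_j(I)\Pi_n\Psi\|^2\Big)^{1/2}\lesssim
n^2\Lambda\,\ell^{(1-j)/4}\|\Psi\|.
\end{equation}
These bounds hold for the lift at any piecewise continuous level $r(t)$. For the
difference of the lifts at levels $r(t)$ and $r'(t)$, the bounds on $G$ hold
with the additional factor $\sup_t\|e_{r(t)}-e_{r'(t)}\|$.
\end{lmm}
\begin{proof}
We have $\|v(t)\|_{L^2}^2\lesssim Nc_N^3$. The rest of (\ref{e6}), for each
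$G_j$, follows from (\ref{e5}), Lemma \ref{l1} and Cauchy--Schwarz in time.
Summing its square gives (\ref{e7}) for $j=1$. For $j=-1$ and $j=0$, the
integrated kernels applied to $F$ are bounded by
$|I|^{1/2}\|\CC_3F\|_{L^2(I;H)}$ and $|I|^{1/4}\|\CC_2F\|_{L^2(I;H)}$
respectively, up to constants and frequency cutoffs. We sum the squares and use
Lemma \ref{l1} on $[0,T]$.

For a lift, each variable has an additional label in $L^2(0,T)$. We take the
traces first, with values in the space of labels, and then contract the labels
with the unit vector $e_{r(t)}$. This proves the last two statements.
\end{proof}

\subsection{Flows and iterated integrals}
We call a time dependent field on $\X$ or $\Omega$ \emph{admissible} if it is a
continuous polynomial map of degree at most three into the Cameron--Martin
space, it is piecewise continuous in time, its operator $G$ is skew-symmetric,
and (\ref{e6}) holds. Skew-symmetry means that the Gaussian divergence vanishes.

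We use the following case of \cite[Theorem 1.2]{AF}. Suppose that a
Cameron--Martin valued field has zero divergence, and that its norm and the
Hilbert--Schmidt norm of its gradient are in $L^1_tL^2$. Then it has a flow
defined almost everywhere which preserves the Gaussian measure. This applies to
admissible fields in both directions of time. Trajectories are unique since the
fields are locally Lipschitz.

Let $\phi_{s\to t}$ be the flow and $U(t,s)F=F\circ\phi_{t\to s}$. This isometry
of every $L^p$ transports densities and their square roots. Let
$$G^{(j)}([s,t])=\int_{s<t_1<\dots<t_j<t}G(t_j)\cdots G(t_1)\,dt_1\cdots dt_j,
\qquad G^{(0)}=1.$$
The chain rule gives $U(t,s)F=F+\int_s^tU(t,r)G(r)F\,dr$ for cylindrical
polynomials, and then by density for $F$ in the domain of $\NN^2$. If $F$ is in
the domain of all powers of $\NN$, iteration gives
\begin{equation}\label{e8}
U(t,s)F=\sum_{j=0}^JG^{(j)}([s,t])F+\int_s^tU(t,r)G(r)G^{(J)}([s,r])F\,dr.
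\end{equation}

Now lift the field $v(t)$ of (\ref{e3}) at level $t$. Then
$y_t\circ\phi_{s\to t}$ solves (\ref{e3}) from $y_s$, driven by the increments
of $\omega$ after time $s$. So the solution of (\ref{e3}) started at a time
$s>0$ with a density $\rho$ is global. It has a density $\TP^N_{s,t}\rho$ at
time $t$, which is the density of $y_t$ under $|U(t,s)\sqrt{\rho(y_s)}|^2\PP$.
In particular $\TP^N_{s,t}1=1$. These operators commute with changes of phase.

\begin{lmm}\label{l3}
Let $G(t)$ be operators which change the order of a chaos by at most three.
Suppose that $\|G(t)\Pi_n\|\leq n^2AM$ and $\|G(I)\Pi_n\|\leq n^2A|I|^{1/2}$ for
all $n\geq1$ and all $I$. Fix $\theta\in(0,1)$ and put
$z=n^2AM^\theta|I|^{1/2}$. Then $\|G^{(j)}(I)\Pi_n\|\lesssim z^j$ for each fixed
$j$. If $G$ is skew-symmetric, the unitary propagator $U_n$ of $\Pi_nG\Pi_n$
satisfies
$$\big\|\big(U_n(I)-1-G^{(1)}(I)-G^{(2)}(I)\big)\Pi_{n-6}\big\|\lesssim z^3.$$
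\end{lmm}
\begin{proof}
Interpolation gives $\|G(I)\Pi_n\|\leq n^2AM^\theta|I|^\beta$ with
$\beta=(1+\theta)/2>1/2$. Young's inequality \cite{Yo} states that, if $Y$
vanishes at the left end of $I$, the $\beta$-H\"older seminorms on $I$ satisfy
$[\int dX\,Y]_\beta\leq C_\beta|I|^\beta[X]_\beta[Y]_\beta$. The first claim
follows by induction. For $\Pi_nG\Pi_n$ the induction gives the bound $(Cz)^j$
with $C$ independent of $j$. We sum the series of $U_n$ if $Cz\leq1/2$, and use
unitarity otherwise.
\end{proof}

\section{Truncation in the Wiener chaos}\label{s3}

The first lemma holds on any Gaussian space $(E,\PP)$. It makes no assumption on
the size of the polynomial on the exceptional event.

\begin{lmm}\label{l4}
Let $F\in L^4$, let $f$ have degree at most $d$, where $d\geq1$ is an integer,
and let $B$ be an event. If $n\geq36d^2$, then
$$\|(1-\Pi_n)F\|^2\leq10\|(F-f)1_{B^c}\|^2+Cd\,\PP(B)^{1/2}\|F\|_{L^4}^2,$$
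where $C$ is an absolute constant.
\end{lmm}
\begin{proof}
Let $\omega,\omega'$ be independent with law $\PP$ and put
$\omega^\theta=\omega\cos\theta+\omega'\sin\theta$. If $F_r$ is the component of
$F$ in the chaos of order $r$, Mehler's formula gives
$$\E\,F(\omega^\theta)\bar F(\omega^{\theta'})
=\sum_r\|F_r\|^2\cos^r(\theta-\theta').$$
The $j$-th Fourier coefficient of $\theta\mapsto F(\omega^\theta)$ thus has
second moment $\sum_r\|F_r\|^2\pi_r(j)$, where $\pi_r$ is the law of the simple
random walk after $r$ steps. Applied to $f$, this shows that $f(\omega^\theta)$
is almost surely a trigonometric polynomial of degree at most $d$. Let $\delta$
be the distance in $L^2(d\theta/2\pi)$ from $F(\omega^\theta)$ to these
polynomials. Since $\pi_r([-d,d])\leq3d/\sqrt r\leq1/2$ for $r>n$, we have
$\|(1-\Pi_n)F\|^2\leq2\E\delta^2$.

Let $A=\{\theta:\omega^\theta\in B\}$ and $\beta=(2d+1)|A|$, with the normalized
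measure on the circle. We have $\sup|f|^2\leq(2d+1)\int|f|^2$. If
$\beta\leq1/2$, this gives
$$\int_A|f|^2\leq2\beta\int_{A^c}|f|^2
\leq4\beta\int|F|^2+4\beta\int_{A^c}|F-f|^2,$$
and therefore
$$\delta^2\leq5\int_{A^c}|F-f|^2+2\int_A|F|^2+8\beta\int|F|^2.$$
If $\beta>1/2$ the last inequality is trivial. We take expectations, and
conclude by Cauchy--Schwarz and $\E|A|^2\leq\E|A|=\PP(B)$.
\end{proof}

From here to Proposition \ref{p3}, $L$ is a sufficiently large number and
\begin{equation}\label{e9}
R=L^{c_0},\qquad c_0=10^{10},\qquad R\leq N\leq R^2.
\end{equation}
No exponent has been optimized. We fix $\theta$ so small that
$\Lambda N^\theta\leq L$. Lemma \ref{l3} then applies to admissible fields with
$z\lesssim n^2L|I|^{1/2}$.

\begin{prpstn}\label{p1}
Consider an admissible field on $[s,s']$, where $s'-s\leq L^{-10}$. Let
$L\leq m\leq N^{1/5}$ and $n=m^5$. Suppose that $\|\Psi\|\leq1$ and
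$\|\Psi\|_{L^4}\leq e^L$, and put $\Psi'=\Pi_ne^{-\NN/m}\Psi$. Then, for
$t\in[s,s']$,
\begin{gather*}
\|\Psi-\Psi'\|+\|U(t,s)\Psi-U_n(t,s)\Psi'\|\lesssim
m^{-1/2}\|\NN^{1/2}\Psi\|+N^{-5},\\
\|(1-\Pi_{n-6})U_n(t,s)\Psi'\|\lesssim N^{-5}.
\end{gather*}
\end{prpstn}
\begin{proof}
\textbf{Step 1:} The flow is close to a polynomial. We have
$$\phi_{t\to s}={\rm Id}-\int_s^tU(t,r)v(r)\,dr.$$
We apply (\ref{e8}) to the Hilbert valued polynomial $v(r)$. This gives
$\phi_{t\to s}=\phi^0+\varepsilon$, where $\phi^0-{\rm Id}$ has degree at most
$2J+3$, and both $\phi^0-{\rm Id}$ and $\varepsilon$ take their values in the
Cameron--Martin space. Take $p=L^2$. Since $U$ is an isometry of $L^p$, Lemma
\ref{l3} yields
$$\|\varepsilon\|_{L^p}\leq C_J\,p^{J+3}N^3(L\cdot L^{-5})^J=C_JN^3L^{6-2J}.$$
By (\ref{e9}), this is at most $N^{-20}/e$ for a suitable absolute constant $J$.
The event $B=\{\|\varepsilon\|>N^{-20}\}$ then has probability at most
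$e^{-L^2}$.

\textbf{Step 2:} The degree stays small. Let $\Psi''=e^{-\NN/m}\Psi$ and
$F(t)=U(t,s)\Psi''$, so that $\|F(t)\|_{L^4}\leq e^L$. Choose a cylindrical
polynomial $g$ of degree at most $m^2$ with $\|\Psi''-g\|\leq2e^{-m}$. Its
derivatives satisfy $\|\nabla^jg\|\leq(2m)^j\|g\|$ in $L^2$ with values in the
Hilbert--Schmidt tensors. The function $f=g\circ\phi^0$ has degree $O(m^2)$. We
expand $g$ by Taylor's formula at the point $\phi_{t\to s}(\omega)$, whose law
is the Gaussian measure. We obtain
$$\|(F(t)-f)1_{B^c}\|\lesssim e^{-m}+\sum_{j\geq1}\frac{(2mN^{-20})^j}{j!}
\lesssim N^{-10}.$$
Lemma \ref{l4} and the bound $m^2e^{2L-L^2/2}\leq N^{-20}$ now give
$\|(1-\Pi_{n-6})F(t)\|\lesssim N^{-10}$.

\textbf{Step 3:} Testing against polynomials, we find
$$\frac d{dt}\Pi_nF=\Pi_nG\Pi_nF+\Pi_nG(\Pi_{n+2}-\Pi_n)F.$$
The last term is $O(n^2N^{-9})$. Since $U_n$ is unitary,
$\|F(t)-U_n(t,s)\Psi'\|\lesssim N^{-5}$. It remains to note that
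$\|\Psi-\Psi''\|\leq m^{-1/2}\|\NN^{1/2}\Psi\|$.
\end{proof}

\begin{rmrk}
The length of the interval does not depend on $m$. The errors made on successive
intervals can therefore be summed once $m$ is large. Lemma \ref{l3} alone would
require intervals shorter than $n^{-4}$.
\end{rmrk}

\section{Approximation by a splitting scheme}\label{s4}

We say that a density $\rho$ is \emph{$L$-regular} if it is phase invariant,
$\|\rho\|\leq e^{2L}$, $\|\NN^{1/2}\sqrt\rho\|\leq L$, and $\rho$ depends only
on the $\la y,\varphi\ra$ with $\varphi$ in a finite dimensional space on which
$\|\varphi\|_\Sigma\leq L\|\varphi\|$. In this section and the next, $\rho$ is
$L$-regular and $1/L\leq s_0<s_1\leq T$.

Let $h=L^{-20000}$. We divide $[s_0,s_1]$ into intervals $I_i=[t_i,t_{i+1}]$,
$0\leq i<i_*$, of length $h$, the last one being possibly shorter. Let
$G^\flat(t)$ be the operator of $v(t)$ lifted at level $t_i$ for $t\in I_i$, and
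$$A_i=\frac12\iint_{I_i^2}{\rm sgn}(t-s)\,G^\flat(t)G^\flat(s)\,ds\,dt.$$

\begin{lmm}\label{l5}
There are skew-adjoint operators $\sigma_i$ on $H$, bounded from $\X$ into $H$,
slow of size $O(\Lambda|I_i|)$ and of Hilbert--Schmidt norm
$O(N\Lambda|I_i|)$, such that for every set of indices
$$\Big\|\sum_i\big(A_i-Q(\sigma_i)\big)\Pi_n\Big\|\lesssim n^4\Lambda^2h^{1/4}.$$
Here $Q(\sigma_i)$ is lifted at level $t_i$.
\end{lmm}
\begin{proof}
We estimate matrix elements between unit vectors $\Psi,\Psi'$ of degree at most
$n+4$.

\textbf{Step 1:} Consider the products $G^\flat_j(t)G^\flat_{j'}(s)$ with
$(j,j')\neq(-1,1)$. Up to a null set, $I_i^2$ is the disjoint union of the
squares $I'\times I''$, where $I',I''$ are the two halves, in either order, of a
dyadic subinterval of $I_i$. The sign is constant on each square. By
(\ref{e7}), a generation of squares of side at most $\ell$ contributes at most
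$$\sum\|G^\flat_{j'}(I'')\Psi\|\,\|G^\flat_{-j}(I')\Psi'\|
\lesssim n^4\Lambda^2\ell^{(2+j-j')/4}\leq n^4\Lambda^2\ell^{1/4}.$$
The sum over the generations is $O(n^4\Lambda^2h^{1/4})$.

The remaining product is $-G^\flat_{-1}(t)G^\flat_{-1}(s)^*$. We put it in normal
order by Wick's theorem. The two factors have the same level, and
$$[a(t,x),a^*(s,x')]=\Gamma,\qquad[b(t,x),b^*(s,x')]=\bar\Gamma,$$
where $\Gamma=\Gamma(t-s,x-x')$ is the integral kernel of $P^2S(t-s)$. It
satisfies $|\Gamma|\lesssim|t-s|^{-1/2}$, and it is conjugated when $(t,x)$ and
$(s,x')$ are exchanged. Below, $c$ and $c'$ stand for $a$ or $b$, and we use
$\int\|c(t,x)F\|^2dx\lesssim\|\NN^{1/2}F\|^2$.

\textbf{Step 2:} The terms without contraction are
$$\iint\chi_N(x)\chi_N(x')\big\la c'(s,x')E(t,x)\Psi,\
c(t,x)E'(s,x')\Psi'\big\ra dx\,dx',$$
with $E,E'\in\{a^2b,ab^2\}$. They are
$O(n\|E(t,\cdot)\Psi\|\,\|E'(s,\cdot)\Psi'\|)$. By Lemma \ref{l1} ii/, their
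integral over $|t-s|\leq h$ is $O(n^4\Lambda^2h)$.

\textbf{Step 3:} The terms with one contraction have the same form, with a
factor $\Gamma$ or $\bar\Gamma$ and with $E,E'\in\{a^2,b^2,ab\}$. If neither
pair is $ab$, the bound on $|\Gamma|$, Schur's test in time and Lemma \ref{l1} i/
give $O(n^3h^{1/2})$.

Suppose that $E=ab$; the case $E'=ab$ is its adjoint. By (\ref{e4}), the
contracted operator then has the same type as $c$, say $a$. Write
$E(t,x)=\frac1{2\pi}\int e^{ikx}\hat E(t,k)dk$. The integral in $x$ can be moved
to the right side of the scalar product, where it gives
$$\int\bar\Gamma\,\chi_N(x)e^{-ikx}a(t,x)\,dx=\big(PS(s)B_{t,k}\,a\big)(x'),
\qquad B_{t,k}=PS(-t)\chi_Ne^{-ikx}PS(t).$$
The operator $B_{t,k}$ is uniformly bounded and independent of $s$. Moreover
$aE'$ is $a^2b$ or $ab^2$. For fixed $(t,k)$, Lemma \ref{l1} ii/ thus bounds the
right side by $Cn^{3/2}\Lambda$ in $L^2(ds\,dx')$. On $I_i\times\R$ the left
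side has norm $O((nh)^{1/2}\|\hat E(t,k)\Psi\|)$. Integrating in $(t,k)$ with
Lemma \ref{l1} iii/, we obtain $O(n^3\Lambda^2h^{1/2})$.

\textbf{Step 4:} Apart from the factor $-\lambda^2ts\,\chi_N(x)\chi_N(x')$, the
terms with two contractions add up to the normal ordering of
$$4|\Gamma|^2\qq(t,x)\qq(s,x')+2\Gamma^2(a^*b)(t,x)(b^*a)(s,x')
+2\bar\Gamma^2(b^*a)(t,x)(a^*b)(s,x').$$
This is symmetric under the exchange of $(t,x)$ and $(s,x')$. Its integral
against ${\rm sgn}(t-s)$ is zero.

\textbf{Step 5:} Apart from the same factor, three contractions give
$$2|\Gamma|^2\big(\Gamma a^*(t,x)a(s,x')+\bar\Gamma b^*(t,x)b(s,x')\big).$$
We exchange the variables in the second term. The contribution to $A_i$ is then
exactly $Q(\sigma_i)$, with
$$\sigma_i=-\lambda^2\iint_{I_i^2}{\rm sgn}(t-s)\,ts\;
PZ_t\,N^2g\big(N^2(t-s),D/N\big)Z_sP\,ds\,dt.$$
We have used that convolution with $|\Gamma|^2\Gamma(\tau,\cdot)$ is the operator
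$S(\tau)N^2g(N^2\tau,D/N)$, where
$$g(\tau,\xi)=\frac1{4\pi^2}\iint\psi^2(\xi-k)\psi^2(\xi-l)\psi^2(\xi-k-l)
e^{-2i\tau kl}dk\,dl.$$
Since $g(-\tau,\xi)=\bar g(\tau,\xi)$, the operator $\sigma_i$ is skew-adjoint.
The Fourier transform of $e^{-2i\tau kl}$ has modulus $\pi/|\tau|$. So $g$ and
each of its derivatives in $\xi$ are $O((1+|\tau|)^{-1})$, and they are supported
in a fixed interval of $\xi$. Hence $g(\tau,D/N)$ is slow of size
$O((1+|\tau|)^{-1})$, and integration gives the size of $\sigma_i$. The other
properties come from the factor $Z_sP$, which maps $\X$ into $H$ and has
Hilbert--Schmidt norm $O(N)$.
\end{proof}

We can now define the scheme. On $I_i$ we use the field
$$\tilde v(t,y)=\frac1{|I_i|}\Big(\int_{I_i}v(r,y)\,dr+\sigma_iy\Big).$$
By Lemmas \ref{l2} and \ref{l5} it is admissible, both on $\X$ and when it is
lifted at level $t_i$ on each $I_i$. The integral of its operator over $I_i$ is
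$Y_i=G(I_i)+Q(\sigma_i)$, and we denote by $e^{Y_i}$ the corresponding isometry
$U(t_{i+1},t_i)$ of $L^2(\mu)$. Put
$$\rho_0=\rho,\qquad\rho_{i+1}=(t_i/t_{i+1})^{\NN/2}e^{Y_i}\rho_i,
\qquad\Psi_i=\sqrt{\rho_i}.$$
Between two points of the grid, this evolution is represented by the flow of the
lifted field $\tilde v$, in the same way as $\TP^N$ is represented by that of $v$.

\begin{prpstn}\label{p2}
We have $d(\TP^N_{s_0,s_1}\rho,\rho_{i_*})\lesssim L^{-1}$. Moreover
\begin{equation}\label{e10}
\|\Psi_i\|_{L^4}\leq e^L,\qquad
\sum_{0<i<i_*}h\|\NN^{1/2}\Psi_i\|^2\lesssim L.
\end{equation}
\end{prpstn}
\begin{proof}
\textbf{Step 1:} The scheme does not increase $\|\rho_i\|$, which gives the first
bound in (\ref{e10}). The entropy $\int\rho\log\rho\,d\mu$ is at most
$\log\|\rho\|^2\leq4L$, and the flows preserve it. Along the semigroup
$e^{-\tau\NN}$ it decreases at the rate $4\|\NN^{1/2}\sqrt\rho\|^2$, and this
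rate is nonincreasing, see \cite{BGL}. As $\log(t_{i+1}/t_i)\geq|I_i|/T$, the
second bound follows.

By (\ref{e10}), every window of length $L^{-10}/3$ inside $(s_0,s_1)$ contains a
point of the grid where $\|\NN^{1/2}\Psi_i\|\lesssim L^6$. So we can divide
$[s_0,s_1]$ into $O(L^{10})$ blocks of length at most $L^{-10}$, each starting
at such a point or at $s_0$. Since $\TP^N$ contracts $d$, it suffices to compare
the two evolutions of $\rho_i$ on a block starting at $t_i$, with an error
$O(L^{-11})$.

\textbf{Step 2:} We work on $\Omega$. Let $G,U$ correspond to $v(t)$ lifted at
level $t$, and $\tilde G,\tilde U$ to the lifted field $\tilde v$. Take
$m=L^{40}$ and $n=m^5$, so that $h=n^{-100}$. Let $J$ be a union of consecutive
intervals of the grid with $|J|\leq n^{-16}$. We claim that
\begin{equation}\label{e11}
\|(U_n(J)-\tilde U_n(J))\Pi_{n-6}\|\lesssim n^7|J|^{3/2}+n^5h^{1/4}
\lesssim n^{-17}.
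\end{equation}
By Lemma \ref{l3}, only the sums of the first two iterated integrals need to be
compared. On $I_j$ we have $\|e_t-e_{t_j}\|^2\leq Lh$. By Lemma \ref{l2} and
Young's inequality, we may replace $G$ by $G^\flat$ in these integrals at a cost
$O(n^4L^3h^{1/2})$. With $X_j=G^\flat(I_j)$ and $Y_j=X_j+Q(\sigma_j)$, the two
sums become
$$\sum_j\Big(X_j+A_j+\frac12X_j^2\Big)+\sum_{j>j'}X_jX_{j'}
\qquad\text{and}\qquad
\sum_j\Big(Y_j+\frac12Y_j^2\Big)+\sum_{j>j'}Y_jY_{j'}.$$
They differ by $\sum(A_j-Q(\sigma_j))$ and by quadratic terms containing a factor
$Q(\sigma_j)$. In the latter we first sum the other factor over its interval of
indices and use (\ref{e6}). Their total is $O(n^3\Lambda^2|J|^{3/2})$. Lemma
\ref{l5} now gives (\ref{e11}).

\textbf{Step 3:} We apply Proposition \ref{p1} to $\Psi=\Psi_i(y_{t_i})$ and to
both fields on the block. We divide the block into $O(n^{16})$ intervals $J$ and
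write $U_n-\tilde U_n$ as a telescoping sum, in which each difference
$U_n(J)-\tilde U_n(J)$ acts on a vector $U_n(t,t_i)\Psi'$. These vectors have
degree at most $n-6$, up to an error $O(N^{-5})$. At the end of the block we get
$$\|U\Psi-\tilde U\Psi\|\lesssim L^{-20}L^6+n^{16}(n^{-17}+N^{-5})
\lesssim L^{-14}.$$
This bounds the Hellinger distance of the two measures on $\Omega$, and thus
that of their marginals at the end of the block.
\end{proof}

\section{Removal of the cutoffs}\label{s5}

In this section we work on $L^2(\mu)$, and $Y=G(I)+Q(\sigma)$ is one of the
operators $Y_i$.

\subsection{Slowly varying changes of phase}
The sensitivity of $\Psi$ to such changes is measured by
$$\alpha(\Psi)=\sup_{\zeta\neq0}|\zeta|^{-1/4}
\big(\|Q({\rm Re}\,w_\zeta)\Psi\|+\|Q({\rm Im}\,w_\zeta)\Psi\|\big),$$
where ${\rm Re}\,w$ and ${\rm Im}\,w$ are the self-adjoint parts of $w$. The next
lemma shows that $\alpha$ grows only additively along the scheme.

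\begin{lmm}\label{l6}
For all $\zeta$, $\|[Q(w_\zeta),Y]\Pi_n\|\lesssim n^2\Lambda|\zeta|^{1/4}$.
\end{lmm}
\begin{proof}
Let $w=w_\zeta$, and let $w_j$ be its action on the $j$-th variable. The
commutator of $Q(w)$ with a monomial is the monomial whose kernel is the
commutator with the sum of the $w_j$ or $-w_j^{\rm T}$. So we may assume that
$|\zeta|\leq1$. The term $Q([w,\sigma])$ satisfies the bound. By Lemma \ref{l1},
moving $w$ through the slow operators in (\ref{e5}) costs $O(\Lambda|\zeta|)$.
It remains to move $w$ through the traces. Let $q_t=q+2tp$ and
$M=2|\zeta|^{-1/2}$.

A computation on plane waves gives
$$w\CC_3-\CC_3(w_1-w_2^{\rm T}+w_3)
=\CC_3w_3\big(e^{iq_tk}-1\big)+\CC_3w_1\big(e^{-iq_t(k+p)}-1\big).$$
On the part of the spectrum where $|k|\leq M$, we expand the exponentials in
power series, which separates $t$ from $k$. Lemma \ref{l1} ii/ gives the bound
$C\Lambda|\zeta|M$ in $L^2(0,T;H)$. The left hand side is symmetric in the first
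and third variables, so the same holds where $|l|\leq M$. Where $|k|,|l|>M$, we
treat the four terms of the left hand side separately. Each $w_j$ shifts
frequencies by at most one, so that $|kl|\geq M^2/4$ after its action. We
integrate by parts against the Lipschitz function $tPZ_t$ and use the second part
of ii/. This gives $O(\Lambda/M)$. The bound is proved for $G_{-1}$, and it
follows for $G_1$ by taking adjoints.

In the same way, with $w'=w_{(p,q/2)}$,
$$\CC_2w_j=e^{ipq_t/4}\,w'\,\CC_2\,e^{\pm iq_t\eta/2},\qquad j=1,2.$$
We expand the exponentials where $|\eta|\leq M$ and use the second part of i/
where $|\eta|>M$. We obtain
$$\|(\CC_2w_j-w'\CC_2)F\|_{L^2(0,T;H)}\lesssim(|\zeta|M+M^{-1/2})\|F\|
\lesssim|\zeta|^{1/4}\|F\|.$$
We use this for $\zeta$ on the right of $\CC_2^*Z_{t/2}\CC_2$, and its adjoint
for $-\zeta$ on the left. What remains is $2\CC_2^*[w',Z_{t/2}]\CC_2$, whose
contribution is $O(|\zeta|)$.
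\end{proof}

\subsection{Localization in position and frequency}
On functions of any number of variables, define the multipliers
$$\Theta_x=\min\big(1,\max_j|x_j|/R\big),\qquad
\Theta_\xi=\min\big(1,\max_j|\xi_j|/R\big),\qquad\Theta=\Theta_x+\Theta_\xi.$$
They act on each chaos, and vanish on constants. Let
$\beta(\Psi)=\la\Theta\Psi,\Psi\ra^{1/2}$. When $w_\zeta$ acts on one variable,
its commutators with $\Theta_x$ and $\Theta_\xi$ are $O(\min(1,|\zeta|/R))$, and
$$\|(w_\zeta-1)F\|\lesssim(1+R|\zeta|)\big(\|\Theta_xF\|+\|\Theta_\xi F\|\big)
+|\zeta|\,\|F\|.$$
So $\alpha(\Theta\Psi)\lesssim\alpha(\Psi)+n\|\Psi\|$ if $\Psi$ has degree at
most $n$. If $B$ is $P$ or $Z_t$, or a conjugate of these, acting on one
variable, we also get
\begin{equation}\label{e12}
\|[\Theta,B]\|\lesssim R^{-1},\qquad
\|(B-1)F\|\lesssim\|\Theta_xF\|+\|\Theta_\xi F\|+R^{-1}\|F\|.
\end{equation}

\begin{lmm}\label{l7}
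Let $1/R\leq\kappa\leq1/2$ and $K=\kappa^{-2}$. There are skew-symmetric
operators $Y^\kappa$ and $Y^\kappa_\infty$, the second one independent of
$N,\psi,\chi$, with the following properties. If $\Psi,\Psi'$ have degree at
most $n$ and norm at most one, then
\begin{align}
|\la(Y-Y^\kappa)\Psi,\Psi'\ra|&\lesssim
n^2\Lambda\kappa^{1/4}(1+\alpha(\Psi))(1+\alpha(\Psi')),\label{e13}\\
\|[\Theta,Y^\kappa]\Pi_n\|&\lesssim n^2K^2/R,\label{e14}\\
|\la(Y^\kappa-Y^\kappa_\infty)\Psi,\Psi'\ra|&\lesssim
n^2K\big(\beta(\Psi)+\beta(\Psi')+K/R\big).\label{e15}
\end{align}
\end{lmm}
\begin{proof}
Let $\vartheta$ be smooth, real and even, equal to one on $[-1,1]$ and supported
in $[-2,2]$. Put
$$m_1=\vartheta(k/\kappa)+\vartheta(l/\kappa),\qquad
m_0=(1-m_1)\vartheta(k/K)\vartheta(l/K),\qquad m_2=1-m_0-m_1.$$
We define $Y^\kappa$ as $G(I)$, with $\CC_3$ replaced by
$\CC_3^\kappa=\CC_3m_0$ and $\CC_2$ by $\CC_2^\kappa=\CC_2\vartheta(\eta/K)$ in
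(\ref{e5}). For $Y^\kappa_\infty$ we also replace $P$ and $\chi_N$ by one.

\textbf{Step 1:} Proof of (\ref{e13}). As $\sigma$ is slow,
$\|Q(\sigma)\Psi\|\lesssim\Lambda N^{-1/4}\alpha(\Psi)$. The change in $G_0(I)$
is $O(n^2K^{-1/2})$ by Lemma \ref{l1} i/. On the support of $m_2$ we have
$|kl|\geq\kappa K=1/\kappa$. By ii/ and an integration by parts, this symbol
contributes $O(n^2\Lambda\kappa^{1/2})$.

By the symmetry of the chaos kernels, the two terms of $m_1$ give equal
contributions to $G_{-1}(t)$. Their sum is
$$-2i\lambda t\int\chi_N\,\qq\;\vartheta(D/\kappa)(ab)\,dx
=-\frac{i\lambda t}\pi\int\vartheta(k/\kappa)\,Q(B'_{t,k})\,
\widehat{ab}(t,k)\,dk,$$
where $B'_{t,k}=PZ_t\,w_{(k,-2tk)}P$. Since $P$ and $Z_t$ are slow and
$|k|\leq2\kappa$, we have
$\|Q(B'_{t,k})^*\Psi'\|\lesssim\kappa^{1/4}\alpha(\Psi')$. Lemma \ref{l1} iii/
then bounds the matrix element by $Cn\Lambda\kappa^{1/4}\alpha(\Psi')$. For $G_1$
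the roles of $\Psi$ and $\Psi'$ are exchanged.

\textbf{Step 2:} Proof of (\ref{e14}). If $f$ is the Fourier transform of
$m_0e^{-2itkl}$, suitably normalized, then
$$\CC_3^\kappa F(x)=\iint f(z,z')F(x+z,x+z+z',x+z')\,dz\,dz'.$$
The change of variables from $(x,z,z')$ to the arguments of $F$ has Jacobian one.
By Cauchy--Schwarz, $\|\CC_3^\kappa\|\leq\|f\|\lesssim K$. Whatever the other
variables are, the values of $\Theta_x$ before and after the trace differ by at
most $(|z|+|z'|)/R$. The commutator with $\Theta_x$ is thus bounded by
$CR^{-1}\|\nabla(m_0e^{-2itkl})\|\lesssim K^2/R$. The values of $\Theta_\xi$
differ by $O(K/R)$, so its commutator is also $O(K^2/R)$.

The operator $\CC_2^\kappa$ has the form $F\mapsto\int f(z)F(x+z,x-z)dz$. We
count the frequency of its output variable with a factor $1/2$ in $\Theta_\xi$.
The same argument shows that it has norm $O(K^{1/2})$ and commutators
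$O(K^{3/2}/R)$. Together with (\ref{e12}), this gives (\ref{e14}).

\textbf{Step 3:} Proof of (\ref{e15}). We remove the slow operators from the
kernels one at a time, starting from the outside. Each of them, except
$Z_{t/2}$, then acts directly on a variable of $\Psi$ or $\Psi'$, and we use
(\ref{e12}). For $Z_{t/2}$ we apply (\ref{e12}) to $\CC_2^\kappa F$ and commute
$\Theta_x,\Theta_\xi$ with $\CC_2^\kappa$ by Step 2.
\end{proof}

\subsection{Comparison of two regularizations}

\begin{prpstn}\label{p3}
Let $(N,\psi,\chi)$ and $(N',\psi',\chi')$ both satisfy (\ref{e9}). The
corresponding schemes started from $\rho$ satisfy
$d(\rho_{i_*},\rho'_{i_*})\lesssim L^{-1}$.
\end{prpstn}
\begin{proof}
\textbf{Step 1:} We truncate the chaos again, now with $m=h^{-6}$ and $n=m^5$.
Let $Y_{i,n}=\Pi_nY_i\Pi_n$ and
$$M_i\Phi=\big((t_i/t_{i+1})^{\NN/2}|\Phi|^2\big)^{1/2},\qquad
\Phi_0=\Psi_0,\qquad\Phi_{i+1}=M_ie^{Y_{i,n}}\Pi_n\Phi_i.$$
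The map $M_i$ preserves the norm, and it is $1$-Lipschitz by Minkowski's
inequality. Also $\Psi_{i+1}=M_ie^{Y_i}\Psi_i$. By (\ref{e10}),
$\|\NN^{1/2}\Psi_i\|\lesssim1/h$ for $i<i_*$. Proposition \ref{p1} gives
$\|e^{Y_i}\Psi_i-e^{Y_{i,n}}\Pi_n\Psi_i\|\lesssim h^2$. Summing over $i$, we find
$\|\Psi_{i_*}-\Phi_{i_*}\|\lesssim h$. The same holds for the second scheme.

\textbf{Step 2:} The maps $\Pi_n$ and $M_i$ do not increase $\alpha$ or $\beta$.
This is clear for $\Pi_n$. If $w$ is self-adjoint, $e^{i\theta Q(w)}$ is the
composition with a unitary map of $H$, so it commutes with $M_i$. Hence
$\|(e^{i\theta Q(w)}-1)M_i\Phi\|\leq|\theta|\,\|Q(w)\Phi\|$, which proves the
claim for $\alpha$.

Let $V_r$ be the space of functions of the restriction of $y$ to $[-r,r]$. Then
$$\la\Theta_x\Phi,\Phi\ra=\frac1R\int_0^R{\rm dist}(\Phi,V_r)^2dr.$$
Since $M_iV_r\subset V_r$, the map $M_i$ does not increase these distances. The
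same argument applies to $\Theta_\xi$, with the Fourier transform of $y$.

\textbf{Step 3:} Since $\rho$ is $L$-regular, $Q(1)\Psi_0=0$, and the kernels of
$\Psi_0$ lie in tensor products of a space on which
$\|(w_\zeta-1)\varphi\|\leq L|\zeta|\,\|\varphi\|$ and of its conjugate. Thus
$\alpha(\Pi_n\Psi_0)\lesssim nL$, and similarly
$\beta(\Pi_n\Psi_0)^2\lesssim nL/R$.

Consider a curve $\Phi(\theta)=e^{\theta Y_{i,n}}\Pi_n\Phi_i$,
$0\leq\theta\leq1$. By Lemma \ref{l6} and unitarity, $\alpha$ increases by at
most $Cn^2\Lambda$ along it. There are fewer than $n$ steps and $\Lambda\leq n$,
so $\alpha\lesssim n^4$ on all these curves. Next, by (\ref{e13}) and (\ref{e14}),
\begin{align*}
\frac d{d\theta}\beta(\Phi)^2&=\la[\Theta,Y_i^\kappa]\Phi,\Phi\ra
+2{\rm Re}\la(Y_i-Y_i^\kappa)\Phi,\Theta\Phi\ra\\
&\lesssim n^2\kappa^{-4}R^{-1}+n^{11}\kappa^{1/4}.
\end{align*}
We take $\kappa=R^{-1/5}$ and sum over the steps. This gives
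$\beta\lesssim n^6R^{-1/40}$ on all the curves. Both bounds also hold on the
curves $\Phi'(\theta)=e^{\theta Y'_{i,n}}\Pi_n\Phi_i$, which only differ by their
last step.

\textbf{Step 4:} We now use (\ref{e13}) and (\ref{e15}) with $\kappa=R^{-1/100}$.
The operator $Y^\kappa_\infty$ is the same for both regularizations. Therefore
$$\frac d{d\theta}\|\Phi-\Phi'\|^2=-2{\rm Re}\la(Y_i-Y_i')\Phi,\Phi'\ra
\lesssim n^{11}R^{-1/400}+n^8R^{-1/200}.$$
The steps of the second truncated scheme are $1$-Lipschitz. So the two truncated
schemes end at a distance $O(n^7R^{-1/800})$. Since $n=L^{600000}$, this is
$O(L^{-1})$.
\end{proof}

\begin{crllr}\label{c1}
Let $L$ be large, let $\rho$ be $L$-regular and let $1/L\leq s<t\leq T$. For any
two regularizations with $N,N'\geq L^{c_0}$,
$$d(\TP^N_{s,t}\rho,\TP^{N'}_{s,t}\rho)\lesssim L^{-1}.$$
\end{crllr}
\begin{proof}
If $N,N'\leq L^{2c_0}$, this follows from Propositions \ref{p2} and \ref{p3}. The
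hypotheses on $\rho$ and $s$ remain true for $L^2,L^4,\dots$, and we add the
corresponding estimates.
\end{proof}

\section{Convergence of the solutions}\label{s6}

Let $u_0\in\Sigma$. When $\lambda=0$, the density of $y_N(t)$ is
$$\nu_t(y)=\exp\big(2t^{-1/2}{\rm Re}\la y,u_0\ra-t^{-1}\|u_0\|^2\big).$$
It satisfies $\|\nu_t\|_{L^q}=\exp((q-1)\|u_0\|^2/t)$ and
$\|\NN^{1/2}\sqrt{\nu_t}\|^2\lesssim1/t$. These quantities are unbounded as $t$
tends to zero, so small times need a separate argument.

\begin{prpstn}\label{p4}
The solution of (\ref{e2}) is global, and $y_N(t)$ has a density $\rho^N_t$ for
every $t>0$. For every fixed $\theta>0$, we have
$d(\rho^N_t,\nu_t)\lesssim t^{1/4}$ when $t\leq N^{-\theta}$.
\end{prpstn}
\begin{proof}
For fixed $N$, the nonlinear term of (\ref{e2}) is a continuous $H$-valued
process near $t=0$. We stop it when its norm exceeds its initial value by one,
and apply Girsanov's theorem. It follows that the total variation distance
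between $\nu_s\mu$ and the law of $y_N(s)$, with a cemetery point for blow-up,
tends to zero with $s$. Solutions started with a density are global. So $u_N$ is
global and $\rho^N_t=\lim_{s\to0}\TP^N_{s,t}\nu_s$. By summation over dyadic
times, it suffices to prove that
$d(\TP^N_{t/2,t}\nu_{t/2},\nu_t)\lesssim t^{1/4}$.

Let $g=(t/2)^{-1/2}e_{t/2}\otimes u_0$. Let $V$ be the unitary operator of
$L^2(\PP)$ which translates by $g$ and multiplies by the square root of the
Cameron--Martin density. Then $V1=\sqrt{\nu_{t/2}(y_{t/2})}$, and $y_t$ has the
density $\nu_t$ under $|V1|^2\PP$. It is therefore enough to bound
$\|U(t,t/2)V1-V1\|$.

For $r\in[t/2,t]$, the operator $G^g(r)=V^*G(r)V$ is obtained from (\ref{e4}) by
adding $\frac12r^{-1/2}PS(r)u_0$ to $a(r,\cdot)$ and its conjugate to
$b(r,\cdot)$. The terms of degree $j$ in $u_0$ are obtained by contracting $j$
variables of the kernels of $G$ with $g/2$ or its conjugate. The kernels
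(\ref{e5}) carry a factor $O(t)$, and $\|g\|\lesssim t^{-1/2}$. So the terms with
$j\leq2$ still satisfy the bounds (\ref{e6}). The terms with $j=3$ are linear in
the creation and annihilation operators, with coefficients of norm
$O(t^{-1/2}\|u_0\|_{H^1}^3)$. Those with $j=4$ cancel. Hence, for
$I\subset[t/2,t]$,
$$\|G^g(r)\Pi_n\|\lesssim n^2(N+t^{-1/2}),\qquad
\|G^g(I)\Pi_n\|\lesssim n^2\Lambda|I|^{1/2}.$$
Since $N\leq t^{-1/\theta}$, Lemma \ref{l3} with a small enough exponent gives
$\|(G^g)^{(j)}(I)1\|\lesssim t^{j/4}$. We apply (\ref{e8}) to $F=V1$. The
remainder is $O((N+t^{-1/2})t^{J/4})$, which is $O(t^{1/4})$ for a large fixed $J$.
\end{proof}

We denote by $[u]$ the class of $u$ in the Polish space $\X/U(1)$ of
distributions modulo a constant phase. It determines $u\otimes\bar u$, and is
determined by it. We denote by $\dot\rho$ the average of a density over the
changes of phase. The law of $[y_N(t)]$ is described by $\dot\rho^N_t$.

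\begin{thrm}\label{t1}
Let $\lambda\in\R$ and $u_0\in\Sigma$. There is a Markov process
$([u(t)])_{t\geq0}$ in $\X/U(1)$, whose law does not depend on $\psi$ and
$\chi$, such that the following holds for every $T>0$. The exponents $\gamma>0$
and $r$ are absolute constants.

\noindent i/ The total variation distance between the laws of $[u_N(t)]$ and
$[u(t)]$ is $O(N^{-\gamma})$, uniformly in $t\leq T$. Also $[u(t)]$ tends to
$[u_0]$ in probability as $t\to0$.

\noindent ii/ For $0<s<t$, the operators $\TP^N_{s,t}$ converge strongly on the
phase invariant functions of $L^1(\mu)$. Their limits $\TP_{s,t}$ are the
transition operators of $[t^{-1/2}S(-t)u(t)]$, and $\TP_{s,t}1=1$.

\noindent iii/ For $0<s_0<T$, $u_N\otimes\bar u_N$ converges in law to
$u\otimes\bar u$ in $C([s_0,T];\mathcal H^{-r}(\R^2))$.

\noindent iv/ The law of $[t^{-1/2}S(-t)u(t)]$ has a phase invariant density
$\dot\rho_t$, and
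$$\|\dot\rho_t\|_{L^q(\mu)}\leq\exp\big((q-1)\|u_0\|^2/t\big),
\qquad1<q<\infty.$$
\end{thrm}
\begin{proof}
\textbf{Step 1:} Laws at one time. Given a large $N$, let $L=N^{1/c_0}$ and
$s=L^{-1/2}$. The norm $\|\rho\|$ and the quantity
$\|\NN^{1/2}\sqrt\rho\|^2$ are convex in $\rho$, so $\dot\nu_s$ is $L$-regular.
Take another regularization with $N\leq N'\leq N^2$. We use Proposition \ref{p4}
up to time $s$, and Corollary \ref{c1} afterwards. This gives
$$\sup_{0<t\leq T}d(\dot\rho^N_t,\dot\rho^{N'}_t)\lesssim s^{1/4}+L^{-1}
\lesssim N^{-\gamma},\qquad\gamma=\frac1{8c_0}.$$
Summing along $N,N^2,N^4,\dots$, we obtain a limit $\dot\rho_t$ which does not
depend on $\psi,\chi$, with the same rate. The choice $N=1/t$ in Proposition
\ref{p4} shows that $d(\dot\rho_t,\dot\nu_t)\to0$ as $t\to0$. This gives i/.

\textbf{Step 2:} Transition operators. Let $f$ be a phase invariant polynomial in
finitely many Hermite coefficients of $y$, with $\|f\|=1$. Then $|f|^2$ is
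$L$-regular for all large $L$. Such densities are dense among the phase invariant
ones, and the $\TP^N_{s,t}$ are contractions of $L^1(\mu)$. Corollary \ref{c1}
gives their strong convergence, to limits independent of $\psi,\chi$.

If $f_1,\dots,f_j$ are bounded and phase invariant and $0<t_1<\dots<t_j$, it
follows that
$$\E\prod_if_i(y_N(t_i))\longrightarrow
\int f_j\,\TP_{t_{j-1},t_j}\big(f_{j-1}\cdots
\TP_{t_1,t_2}(f_1\dot\rho_{t_1})\big)\,d\mu.$$
The limits are consistent, and they are the finite dimensional laws of a Markov
process. This defines $[u]$ and proves ii/.

\textbf{Step 3:} Tightness. Suppose first that $u_0=0$, so that $y_N(t)$ has law
$\mu$. Let $f(y)=|\la y,\varphi\ra|^2$, where $\varphi$ is a Schwartz function
with $\|\varphi\|=1$. We claim that, uniformly in $N$,
\begin{equation}\label{e16}
\E|f(y_N(t))-f(y_N(s))|^4\leq C\|\varphi\|_\Sigma(t-s)^{3/2},
\qquad s_0\leq s<t\leq T.
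\end{equation}
Put $F=f(y_t)$ on $\Omega$. Then $\|F-f(y_s)\|_{L^4}\leq C(t-s)^{1/2}$. For every
fixed $\theta>0$ we also have
$$\|F\circ\phi_{s\to t}-F\|_{L^4}=\|F-U(t,s)F\|_{L^4}
\lesssim N^{2\theta}(t-s)^{1/2}.$$
This is trivial if the right hand side exceeds one. Otherwise it follows from
Lemma \ref{l3} and (\ref{e8}) with $J$ large.

Take $L=C'\|\varphi\|_\Sigma(t-s)^{-2}$ with $C'$ large, and
$\theta=1/(32c_0)$. For $N\leq L^{c_0}$ the left hand side of (\ref{e16}) is at
most $CL^{1/4}(t-s)^2$, as required. For larger $N$ we expand it as a combination
of the integrals $\int f^{4-j}\,\TP^N_{s,t}(f^j)\,d\mu$. The normalized functions
$f^j$ are $L$-regular, and their images are bounded in $L^2$. We have
$$\Big|\int f^{4-j}(\rho-\rho')d\mu\Big|\leq
\|f^{4-j}\|_{L^4}\|\sqrt\rho+\sqrt{\rho'}\|_{L^4}\,d(\rho,\rho').$$
By Corollary \ref{c1}, each integral is within $O(1/L)$ of its value for
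$N=L^{c_0}$. This proves (\ref{e16}).

By polarization, the Hermite coefficients of $y_N\otimes\bar y_N$ satisfy the same
bound, with constants growing polynomially in the indices. Kolmogorov's criterion
and the compactness of the embeddings between the spaces $\mathcal H^{-r}(\R^2)$
give tightness for $r$ large enough. For a general $u_0$, the law of the path
$[y_N]$ on $[s_0,T]$ has the density $\dot\rho^N_{s_0}(y_N(s_0))$ with respect to
the preceding one. By Step 1 these densities are uniformly integrable, so
tightness is preserved. With Step 2, this proves iii/.

\textbf{Step 4:} By Step 1 and Proposition \ref{p2}, $\dot\rho_t$ is the limit in
$L^1$, as $L\to\infty$, of the scheme started from $\dot\nu_s$ at $s=L^{-1/2}$.
The flows preserve the $L^p$ norms. By Nelson's theorem, see \cite{Ja},
$(t_i/t_{i+1})^{\NN/2}$ is a contraction from $L^{p_i}$ into $L^{p_{i+1}}$, where
$p_i=1+(q-1)t_i/t$. The $L^q$ norm at the end of the scheme is thus at most
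$\|\nu_s\|_{L^{p_0}}=\exp((q-1)\|u_0\|^2/t)$. Fatou's lemma gives iv/.
\end{proof}

\begin{rmrk}
Without the factor ${\rm sgn}(t-s)$, the integral in Step 5 of Lemma \ref{l5}
diverges like $\log N$. Formally, the fast waves make the global phase diffuse at
a rate of order $\lambda^2t^2\log N$. This is our reason for working modulo the
phase. This heuristic is not used in the proofs.
\end{rmrk}

\section{Applications to nonlinear optics}\label{s7}

\subsection{Persistence of the Kerr effect}
A renormalized limit could reduce to the linear equation. The next result shows
that this does not happen here. To first order in $\lambda$, a signal
superimposed on white noise is distorted as it is by the deterministic equation.

\begin{prpstn}\label{p7}
Let $0<s<t$, $u_0\in\Sigma$, and let $\varphi$ be a Schwartz function. Put
$$u_1=-i\int_s^tS(-r)\big(|S(r)u_0|^2S(r)u_0\big)dr.$$
Then, as $\lambda\to0$,
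$$\int|\la y,\varphi\ra|^2\,\TP_{s,t}\dot\nu_s\,d\mu
=\|\varphi\|^2+t^{-1}|\la u_0+\lambda u_1,\varphi\ra|^2+o(\lambda).$$
\end{prpstn}
\begin{proof}
The constant in Corollary \ref{c1} is uniform for $|\lambda|\leq1$. Take
$L=\lambda^{-2}$ and $N=L^{c_0}$. As in Step 3 above, replacing $\TP_{s,t}$ by
$\TP^N_{s,t}$ costs $O(\lambda^2)$. The resulting integral is
$\E[\nu_s(y_s)\,F\circ\phi_{s\to t}]$, with $F=|\la y_t,\varphi\ra|^2$. We expand
$F\circ\phi_{s\to t}$ by (\ref{e8}) for the time reversed field. The operator $G$
is proportional to $\lambda$ and $N$ is a power of $1/|\lambda|$. By Lemma
\ref{l3}, the term of order $j$ is $O(|\lambda|^{3j/4})$ in $L^2$, and the
remainder is $O(\lambda^2)$ for $J$ large.

The terms of order zero and one are Gaussian integrals. Under $\nu_s(y_s)\PP$,
the path $\omega(r)$, $r\geq s$, has the law of $u_0+W(r)$. The term of order
zero is $\|\varphi\|^2+t^{-1}|\la u_0,\varphi\ra|^2$. The term of order one is
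$$\frac2t\,{\rm Re}\int_s^t\E\Big[\la r^{1/2}v(r,y_r),\varphi\ra\,
\overline{\la\omega(t),\varphi\ra}\Big]dr.$$
The covariance of the two factors is
$-2i\lambda r\int\chi_N|PS(r)u_0|^2|PS(r)\varphi|^2dx$, which is imaginary. The
product of their means contributes
$2\lambda t^{-1}{\rm Re}(\la u_1,\varphi\ra\overline{\la u_0,\varphi\ra})
+o(\lambda)$, since the cutoffs tend strongly to one.
\end{proof}

If $u_0\neq0$ and $t-s$ is small, $u_1$ is not a multiple of $u_0$. The term of
order $\lambda$ is then nonzero for some $\varphi$. The scaling
$u\mapsto\ell^{-1/2}u(\ell^2t,\ell x)$ preserves the noise and our class of
regularizations, and it changes $\lambda$ into $\ell^3\lambda$. So the family of
transition operators differs from the linear one for every $\lambda\neq0$.

\subsection{Error probabilities}
Let the noise be $\sqrt\epsilon\,W$, with the counterterm multiplied by
$\epsilon$. As in \cite{FKLT,Ga}, the digit $1$ is sent as a pulse
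$u_0\in\Sigma\setminus\{0\}$ and the digit $0$ as the null datum. The receiver
reads $1$ if the field at the coordinate $T$ belongs to a phase invariant Borel
set $A\subset\X$, which may depend on $\epsilon$. An example is a threshold on the
power in a window after a band-pass filter. Let $\PP^{|0}_{\epsilon,N}$ and
$\PP^{|1}_{\epsilon,N}$ be the probabilities of error when $0$ and $1$ are sent.

\begin{prpstn}
For fixed $\epsilon$, the error probabilities converge as $N\to\infty$, uniformly
in $A$. Their limits $\PP^{|0}_\epsilon$ and $\PP^{|1}_\epsilon$ do not depend on
the regularization, and $\PP^{|0}_\epsilon=\mu(A/\sqrt{\epsilon T})$. Let
$E=\|u_0\|^2/T$. If $\PP^{|0}_\epsilon\leq e^{-c/\epsilon}$ with $c>E$, then
$$\PP^{|1}_\epsilon\geq1-\exp\big(-(\sqrt c-\sqrt E)^2/\epsilon\big).$$
\end{prpstn}
\begin{proof}
We apply Theorem \ref{t1} with the coupling $\epsilon\lambda$ and the data $0$
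and $u_0/\sqrt\epsilon$. The first statements follow from i/ and iv/, since
$S(T)$ preserves $\mu$. By iv/ and H\"older's inequality,
$$1-\PP^{|1}_\epsilon\leq e^{(q-1)E/\epsilon}\big(\PP^{|0}_\epsilon\big)^{1-1/q}.$$
We take $q=\sqrt{c/E}$.
\end{proof}

For the soliton $u_0=\sqrt2\,{\rm sech}$ we have $E=4/T$. With white noise and
our normalization, a phase insensitive receiver which detects this soliton with a
probability bounded away from zero therefore satisfies
$\liminf_{\epsilon\to0}\epsilon\log\PP^{|0}_\epsilon\geq-4/T$.

\end{document}
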